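\documentclass[jmp,preprint]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}

\let\epsilon=\varepsilon
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\QNM}{\operatorname{QNM}}
\newcommand{\out}{{\rm out}}
\newcommand{\hor}{{\rm hor}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Extremal Kerr Quasinormal Modes as Viscosity Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the limit of the quasinormal spectrum of a Kerr black hole of unit mass as its rotation becomes extremal, for the Teukolsky equation of any integer spin. Off the negative imaginary axis the limit has two parts. One consists of the quasinormal frequencies of the extremal black hole, which are approached with multiplicities. The other consists of the half-lines $m/2-i[0,\infty)$, $m\in\ZZ\setminus\{0\}$, which fill up with zero-damped modes. We locate the lowest of these modes up to errors $o(\kappa)$, where $\kappa$ is the surface gravity.
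\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

The ringdown of a Kerr black hole is described by its quasinormal frequencies -- see Teukolsky \cite{Teu} and Leaver \cite{Lea} for the classical theory, and Stucker \cite{Stu} and Gajic--Warnick \cite{GWKerr} for recent constructions in the subextremal case. Detweiler \cite{Det} predicted that some of these frequencies approach the real axis as the rotation becomes extremal. Formal and numerical work of Hod \cite{Hod}, Yang et al \cite{Yang1,Yang2}, Richartz \cite{Ric} and Casals--Longo Micchi \cite{CLM} led to the following picture. The spectrum splits into \emph{damped} modes, which tend to frequencies of the extremal black hole, and \emph{zero-damped} modes, which line up along vertical half-lines and become branch cuts in the limit. The proofs we know of concern spherically symmetric spacetimes. Gajic--Warnick \cite{GWRN} defined quasinormal modes of extremal Reissner--Nordstr\"om in a sector and related them to subextremal ones. For Reissner--Nordstr\"om--de Sitter, Joykutty \cite{Joy} showed that zero-damped modes exist and Hintz \cite{Hin} located those of size comparable to the surface gravity. Here we prove this picture for Kerr.

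The method comes from complex absorbing potentials. Zworski \cite{Zw} showed that resonances of $-\Delta+V$, for $V$ of compact support, are limits of eigenvalues of $-\Delta+V-i\epsilon x^2$. Xiong \cite{Xi} extended this to exponentially decaying $V$. He passed to the Fourier side, deformed the operator there (following Nakamura \cite{Nak} and Kameoka--Nakamura \cite{KN}) until its symbol avoids the spectral parameter uniformly in $\epsilon$, and concluded by a Rouch\'e theorem. We follow that plan. It applies because, on the Fourier side, the distance between the two horizons enters the radial equation through a quadratic potential. The transform we use is a form of the one with which Whiting \cite{Whi}, and Teixeira da Costa \cite{TdC} in the extremal case, proved mode stability.

Fix a spin $s\in\ZZ$, and consider the Kerr metric with mass $1$ and rotation parameter $0\le a\le1$. Put
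\[
\epsilon:=\sqrt{1-a^2}.
\]
The horizons are at $r=1\pm\epsilon$, and the surface gravity is $\kappa=\epsilon/(2+2\epsilon)$. For frequency $\omega$ and azimuthal number $m\in\ZZ$ the Teukolsky equation separates \cite{Teu}. The separation constant $E$ is an eigenvalue of $\cA_m(a\omega)$, where
\begin{equation}
\label{eq:ang}
\cA_m(\sigma):=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{(m+s\cos\theta)^2}{\sin^2\theta}+s^2-\sigma^2\cos^2\theta+2s\sigma\cos\theta
\end{equation}
acts on $L^2((0,\pi),\sin\theta\,d\theta)$, with regularity at the poles. In ingoing coordinates the radial equation is
\begin{equation}
\label{eq:rad}
\Delta u''+2\big((1-s)(r-1)-iK\big)u'+\big(2i(2s-1)\omega r-2s-\lambda\big)u=0,
\end{equation}
where, from now on,
\[
\Delta=(r-1)^2-\epsilon^2,\quad K=(r^2+a^2)\omega-am,\quad \lambda=E-s(s+1)+a^2\omega^2-2am\omega .
\]
(Teukolsky's radial function is $\Delta^{-s}e^{-i\int K/\Delta}u$.) Define the half-lines
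\[
R_m:=\tfrac m2-i[0,\infty).
\]
For $a<1$, a point $\omega\notin R_0$ is a quasinormal frequency if, for some eigenvalue $E$, the solution of \eqref{eq:rad} which is outgoing at infinity is smooth at $r=1+\epsilon$. For $a=1$ the horizon condition is defined by analytic continuation to $\omega\notin R_0\cup R_m$. Details, including multiplicities, are in \S\ref{s:cont}. We write $\QNM_m(a)$ for the set of these frequencies. It includes all angular eigenvalues.

\begin{thm}
\label{thm:1}
{\rm (i)} For every $m$, the set $\QNM_m(1)$ is discrete in $\CC\setminus(R_0\cup R_m)$, with finite multiplicities. Uniformly on compact subsets of that region, and with multiplicities,
\[
\QNM_m(a)\to\QNM_m(1),\quad a\to1-.
\]
{\rm (ii)} If $m\neq0$, then $\operatorname{dist}(\omega,\QNM_m(a))\to0$ as $a\to1-$, for every $\omega\in R_m$.

\noindent
{\rm (iii)} For each compact $\cK\subset\CC\setminus R_0$ there is $m_0$ such that $\QNM_m(a)\cap\cK=\emptyset$ for $|m|\ge m_0$ and $\frac12\le a\le1$.
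\end{thm}

Thus the limit in $\CC\setminus R_0$ of the whole spectrum is exactly
\[
\bigcup_{m}\QNM_m(1)\ \cup\ \bigcup_{m\ne0}R_m .
\]
Theorem \ref{thm:3} in \S\ref{s:poc} gives a rate of convergence in (i) and a Bohr--Sommerfeld rule in (ii).

The second result describes the spectrum at distance $\cO(\kappa)$ from the tip of $R_m$, $m\ne0$. For real $\sigma$ the operator $\cA_m(\sigma)$ has simple real eigenvalues $E_l(\sigma)$, $l\ge\max(|m|,|s|)$. Let
\[
\beta_l:=\big(E_l(m/2)+\tfrac14-\tfrac74m^2\big)^{1/2}\in[0,\infty)\cup i(0,\infty).
\]
Only finitely many $\beta_l$ are not real. For real $\beta_l$ put $G_l(\mu):=1/\Gamma(\frac12+\beta_l+\mu)$. For the others put
\begin{equation}
\label{eq:G}
G_l(\mu):=\sum_\pm\frac{\pm\,\Gamma(\pm2\beta_l)^2\,(-2im)^{\mp\beta_l}\,\zeta_l^{\mp1}}
{\Gamma(\frac12\pm\beta_l+\mu)\,\Gamma(\frac12\pm\beta_l-im+s)\,\Gamma(\frac12\pm\beta_l-im-s)},
\end{equation}
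where $|\zeta_l|=1$ and the power has its principal value.

\begin{thm}
\label{thm:2}
Let $m\neq0$, and let $a\to1-$ along a sequence for which $\epsilon^{\beta_l}\to\zeta_l$ whenever $\beta_l\notin\RR$. Then
\[
\big\{\mu\in\CC:\ \tfrac12am+\tfrac i2\epsilon\mu\in\QNM_m(a)\big\}\ \to\ \bigcup_l\,\{\mu:G_l(\mu)=0\},
\]
uniformly on compact sets and with multiplicities. In particular, for every real $\beta_l$ and every $n\in\NN_0$ there is a quasinormal frequency
\[
\omega=\tfrac m2-i\kappa\big(n+\tfrac12+\beta_l+o(1)\big),\quad a\to1-.
\]
\end{thm}

The equation $G_l=0$ is the one obtained formally by matched asymptotics in \cite{TP,Det,Yang2}. For a single value of $E$, the convergence of local solutions when two regular singular points merge is a known phenomenon, see Glutsyuk \cite{Glu}. To control the spectrum one must also exclude large $l$ and $m$, uniformly up to $a=1$. That is done by the deformation in \S\ref{s:est}. For a fixed Kerr--de Sitter metric, large angular eigenvalues were treated by Dyatlov \cite{Dya}. All our statements are local in $\omega$. We make no claim about $R_0$, which is a cut for every $a$ because of the asymptotically flat end.

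\medskip
\noindent
{\bf Notation.} We put $\NN_0=\{0,1,2,\dots\}$ and $\cW(f,g)=fg'-f'g$. We write $f\simeq g$ if $f$ and $g$ differ by a nowhere vanishing holomorphic factor. Arguments, logarithms and roots have their principal values. By the Cauchy data of $f$ we mean $(f,f')$.

\section{analytic continuation}
\label{s:cont}

This section defines the quasinormal frequencies and expresses them through the transformed equation. We use the variables
\begin{equation}
\label{eq:par}
x=r-1,\quad p=-2i\omega,\quad c=2p+2iam,\quad\text{and}\quad \mu=\frac c{2\epsilon}\ \text{ if }\epsilon>0 .
\end{equation}
Then $\omega=\frac12am+\frac i2\epsilon\mu$, as in Theorem \ref{thm:2}. The condition $\omega\notin R_0$ means $p\notin(-\infty,0]$. For $a=1$, the condition $\omega\notin R_m$ means $c\notin(-\infty,0]$. For the moment $E\in\CC$ is a free parameter.

We need the classical theorem on irregular singular points of rank one \cite[Chapter 7, \S2]{Olv}. Let $f=f_0+f_1/Z+\cdots$ and $g=g_0+g_1/Z+\cdots$ be holomorphic at infinity, and let $\xi^2+f_0\xi+g_0$ have distinct roots $\xi_1,\xi_2$. Then, for each branch of the argument, $\Psi''+f\Psi'+g\Psi=0$ has a unique solution with
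\begin{equation}
\label{eq:rank1}
\Psi=e^{\xi_1Z}Z^{-(f_1\xi_1+g_1)/(f_0+2\xi_1)}\big(1+\cO(Z^{-1})\big)
\end{equation}
in closed subsectors of $|\arg((\xi_2-\xi_1)Z)|<3\pi/2$. The expansion can be differentiated. The solution is constructed by successive approximations, so it is holomorphic in parameters and the estimate is locally uniform in them.

For $\Im\omega>0$, let $u_\out$ be the solution of \eqref{eq:rad} with $u_\out\sim e^{-px}x^{-1-2p}$ as $x\to+\infty$. We measure its singularity at the horizon as follows. If $\epsilon>0$, the exponents of \eqref{eq:rad} at $x=\epsilon$ are $0$ and $\nu:=s-p-\mu$. We put
\begin{equation}
\label{eq:B}
B_a(\omega,E):=\lim_{x\to\epsilon+}\frac{(x-\epsilon)^{N-\nu}}{\Gamma(N-\nu)}(-\partial_x)^Nu_\out(x),\quad N\in\NN_0,\ N>\Re\nu .
\end{equation}
For $\nu\notin\NN_0$ this is the coefficient of $(x-\epsilon)^\nu$ in $u_\out$, divided by $\Gamma(-\nu)$.

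If $\epsilon=0$, then \eqref{eq:rank1} with $Z=1/x$ gives solutions asymptotic to $1$ and to $x^{2s-2p}e^{c/x}$ as $x\to0+$. Here $\Re c>0$, and we put
\begin{equation}
\label{eq:B1}
B_1(\omega,E):=\lim_{x\to0+}x^{2p-2s}e^{-c/x}u_\out(x).
\end{equation}
This is $\simeq$ the Wronskian of $u_\out$ with the bounded solution, so it is holomorphic for $\Im\omega>0$.

We now pass to the Fourier side. The function $v=e^{px}u$ satisfies
\[
\Delta(v''-pv')+\big(2(1-s+p)x+c\big)v'-p(1+2p)xv+c_0v=0,
\]
with $c_0=(1-2s-c)p-2s-\lambda$. If $v=\int e^{-xz}w(z)\,dz$, then $\partial_x$ becomes $-z$ and $x$ becomes $\partial_z$. With $Q=z(z+p)$ we obtain
\begin{equation}
\label{eq:w}
(\partial_z^2-\epsilon^2)(Qw)-\partial_z\big[\big(2(1-s+p)z+p+2p^2\big)w\big]+(c_0-cz)w=0 .
\end{equation}
The substitution $w=z^p(z+p)^{-s}\psi$ turns this into
\begin{equation}
\label{eq:psi}
-(Q\psi')'+\Big(\epsilon^2Q+cz+\frac{p^3}z-\frac{s^2p}{z+p}+E+\big(2-\tfrac14a^2\big)p^2+\tfrac12cp\Big)\psi=0 .
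\end{equation}
Finally, let
\[
z=p\sinh^2(y/2),\quad t=y+\log(p/4),\quad \phi=(\sinh y)^{1/2}\psi .
\]
Since $\partial_zQ\partial_z=(\sinh y)^{-1}\partial_y\sinh y\,\partial_y$, we arrive at
\begin{equation}
\label{eq:V}
-\phi''+V\phi=0,\qquad V=\epsilon^2e^{2t}+ce^t+\beta^2+U,
\end{equation}
where $\beta^2=E+\frac14+(\frac74+\frac18\epsilon^2)p^2$ and
\[
U=\frac{cp}4e^{-y}+\frac{\epsilon^2p^2}{16}e^{-2y}+\frac{p^2}{\sinh^2(y/2)}-\frac{s^2}{\cosh^2(y/2)}-\frac1{4\sinh^2y}.
\]
As a function of $y$, the potential $V$ is even, $2\pi i$-periodic, and holomorphic in the half-plane $\Re y>0$. We consider all solutions on this half-plane. For $\Re y\geq1$ and bounded $p$ we have $U=\cO((1+|c|)e^{-\Re y})$.

\medskip
\noindent
{\bf Remark.} In the variable $X=e^{t/2}$, equation \eqref{eq:V} reads
\[
\big(-\partial_X^2-X^{-1}\partial_X+4\epsilon^2X^2+4(\beta^2+U)X^{-2}\big)\phi=-4c\,\phi .
\]
Rotating $X$ by the angle $-\pi/8$ produces the absorbing potential $-4i\epsilon^2X^2$. The half-line $R_m$ then plays the role of the half-line $e^{-i\pi/4}[0,\infty)$ in \cite{Zw,Xi}, which carries the spectrum of the Davies oscillator.
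\medskip

Near $y=0$ we have $V=(4p^2-\frac14)y^{-2}+\cO(1)$. The denominators in the Frobenius recursion are $4j(j+2p)$, $j\ge1$. So for $p\notin(-\infty,0]$ there is a solution
\[
\phi_\out=y^{\frac12+2p}\big(1+\cO(y^2)\big),
\]
holomorphic in $(p,c,\epsilon^2,\beta^2)$.

At infinity we apply \eqref{eq:rank1}. For $\epsilon>0$ we take $Z=e^t$, and get solutions which satisfy, as $\Re t\to+\infty$,
\begin{equation}
\label{eq:asy}
\begin{aligned}
\phi_\hor&\sim\exp\big(-\epsilon e^t-(\mu+\tfrac12)t\big),&&|\Im t|<3\pi/2,\\
\phi_+&\sim\exp\big(\epsilon e^t+(\mu-\tfrac12)t\big),&&|\Im t-\pi|<3\pi/2 .
\end{aligned}
\end{equation}
For $\epsilon=0$ we take $Z=e^{t/2}$. We define $\phi_\hor$ for $c\notin(-\infty,0]$, and $\phi_+$ for $c\notin[0,\infty)$, by
\begin{equation}
\label{eq:asy0}
\begin{aligned}
\phi_\hor&\sim\exp\big(-2\sqrt c\,e^{t/2}-t/4\big),&&|\Im t+\arg c|<3\pi,\\
\phi_+&\sim\exp\big(2i\sqrt{-c}\,e^{t/2}-t/4\big),&&|\Im t-\pi+\arg(-c)|<3\pi .
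\end{aligned}
\end{equation}
In both cases $\phi_\hor$ spans the solutions which decay along $\Im t=0$, and $\phi_+$ spans those which decay along $\Im t=\pi$. The decay is faster than any exponential.

\begin{lem}
\label{lem:cont}
For $a<1$, the function $u_\out$ continues holomorphically to $\omega\notin R_0$. The limit \eqref{eq:B} exists there, is independent of $N$, and vanishes if and only if $u_\out$ is smooth at the horizon. The function $B_1$ continues holomorphically to $\omega\notin R_0\cup R_m$. In all cases
\[
B_a\simeq\cW(\phi_\out,\phi_\hor).
\]
\end{lem}

\begin{proof}
Let $w=z^{2p}(1+\cO(z))$ be the solution of \eqref{eq:w} which corresponds to a multiple of $\phi_\out$. The half-line $z>0$ avoids the singular point $-p$. It is the image of a curve in $\Re y>0$ on which $e^t=z+p/2+\cO(1/z)$ and $\Im t\to0$. Expand $\phi_\out$ in a basis consisting of $\phi_\hor$ and a growing solution given by \eqref{eq:rank1}. As $z\to+\infty$ this gives
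\begin{equation}
\label{eq:winf}
w=(b+o(1))\,z^{-1-\nu}e^{\epsilon z}\ \ (\epsilon>0),\qquad
w=(b+o(1))\,z^{p-s-3/4}e^{2\sqrt{cz}}\ \ (\epsilon=0),
\end{equation}
with $b\simeq\cW(\phi_\out,\phi_\hor)$. If $b=0$, then $w$ decays faster than any power.

For $\Re p>0$ and $x>\epsilon$ we have
\begin{equation}
\label{eq:Lap}
u_\out(x)=\frac{e^{-px}}{\Gamma(1+2p)}\int_0^\infty e^{-xz}w(z)\,dz .
\end{equation}
Indeed, the boundary terms in the derivation of \eqref{eq:w} vanish, so the right side solves \eqref{eq:rad}. By Watson's lemma it has the asymptotics of $u_\out$. Integrating the power series of $z^{-2p}e^{-xz}w$ term by term near $z=0$ continues \eqref{eq:Lap} to $p\notin(-\infty,0]$. The contribution of a bounded interval to the integral is entire in $x$.

Let $\epsilon>0$. By \eqref{eq:winf}, as $x\to\epsilon+$,
\[
\int_1^\infty z^Ne^{-xz}w\,dz=(b+o(1))\,\Gamma(N-\nu)\,(x-\epsilon)^{\nu-N},
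\]
and the integrals with lower powers of $z$ are of smaller order. Hence $B_a=e^{-p\epsilon}b/\Gamma(1+2p)$. If $b=0$, then \eqref{eq:Lap} is smooth up to $x=\epsilon$. If $u_\out$ is smooth up to $x=\epsilon$, the limit \eqref{eq:B} is zero.

Let $\epsilon=0$ and $c>0$. We substitute $z=X^2$ in \eqref{eq:Lap} and apply Laplace's method at $X=\sqrt c/x$. The result is
\[
B_1=2\sqrt\pi\,c^{\,p-s-1/4}\,b/\Gamma(1+2p).
\]
Both sides are holomorphic for $\Im\omega>0$, so they agree there. The right side is the required continuation.
\end{proof}

The operator $\cA_m(0)$ is self-adjoint, with simple eigenvalues $l(l+1)$, $l\ge\max(|m|,|s|)$. The difference $\cA_m(\sigma)-\cA_m(0)$ has norm at most $|\sigma|^2+2|s\sigma|$. Therefore, for bounded $\sigma$ and uniformly in $m$, every eigenvalue of $\cA_m(\sigma)$ satisfies
\begin{equation}
\label{eq:El}
E=l(l+1)+\cO(1)\quad\text{for some } l\ge|m| .
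\end{equation}
For large $l$ there is exactly one such eigenvalue. It is algebraically simple and holomorphic in $\sigma$.

We say that $\omega_0\in\QNM_m(a)$ if $B_a(\omega_0,E)=0$ for some eigenvalue $E$ of $\cA_m(a\omega_0)$. Proposition \ref{prop:large} below shows that, for $\omega$ near $\omega_0$, only eigenvalues in a fixed disc $|E|<L$ can contribute. Choose $L$ so that $\cA_m(a\omega_0)$ has no eigenvalue with $|E|=L$. The \emph{multiplicity} of $\omega_0$ is the order of vanishing at $\omega_0$ of
\begin{equation}
\label{eq:mult}
\omega\mapsto\prod_{E\in\operatorname{Spec}\cA_m(a\omega),\ |E|<L}B_a(\omega,E),
\end{equation}
with eigenvalues repeated according to algebraic multiplicity. The product equals $\det B_a(\omega,\mathbf A(a\omega))$, where $\mathbf A(\sigma)$ is the matrix of $\cA_m(\sigma)$ in a holomorphic basis of the corresponding spectral subspace. It is therefore holomorphic, even where eigenvalues collide.

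\section{uniform estimates for the deformed oscillator}
\label{s:est}

We show that, along suitable contours, the terms of the quadratic form of \eqref{eq:V} lie in one half-plane, uniformly in $\epsilon$. The first consequence is that large angular momenta do not contribute.

\begin{prop}
\label{prop:large}
Let $\cK\subset\CC\setminus R_0$ be compact, $0<\delta<\pi$ and $C_0>0$. There is $L$ with the following property. Suppose that $\omega\in\cK$, $0\le a\le1$, $m\in\ZZ$, and that
\[
\text{\rm (a)}\ \ c\neq0,\ |\arg c|\le\pi-\delta,\qquad\text{or}\qquad\text{\rm (b)}\ \ \epsilon>0,\ |c|\le C_0\epsilon .
\]
Then $B_a(\omega,E)\ne0$ for all eigenvalues $E$ of $\cA_m(a\omega)$ with $|E|\ge L$.
\end{prop}

\begin{proof}
With $l$ from \eqref{eq:El}, put $h=(l+\frac12)^{-1}$, so that $h\to0$ as $L\to\infty$. Since $|m|\le l$,
\[
\beta^2=h^{-2}+\cO(1),\qquad c=\cO(h^{-1}).
\]
Let $\alpha=\frac12\arg c$ in case (a) and $\alpha=0$ in case (b). Then $\cos\alpha\ge\eta:=\sin(\delta/2)$.

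1. Choose $\rho_1>1$ and $\chi\in C^\infty([0,\infty);[0,1])$ with $\chi=0$ on $[0,1]$, $\chi=1$ on $[\rho_1,\infty)$, and $\pi|\chi'|\le\eta/4$. We deform to the contour
\[
y=\gamma(\rho):=\rho-i\chi(\rho)\arg p,\quad\rho>0 .
\]
It lies in $\Re y>0$, and $t$ is real on it for $\rho\geq\rho_1$. Also,
\begin{equation}
\label{eq:kin}
\Re\big(e^{-i\alpha}\gamma'(\rho)^{\pm1}\big)\ge\eta/2 .
\end{equation}

For $\rho\le\rho_1$ we have $V=h^{-2}+\cO(h^{-1})+\cO(\rho^{-2})$. For $\rho\ge\rho_1$ we have $\gamma'=1$ and $V=\epsilon^2e^{2t}+ce^t+h^{-2}+\cO(h^{-1})$. In case (a), the numbers $e^{-i\alpha}\epsilon^2e^{2t}$ and $e^{-i\alpha}ce^t$ have nonnegative real parts. In case (b), $\Re(\epsilon^2e^{2t}+ce^t)\ge-C_0^2/4$. Hence, if $\xi_0$ is large and then $h$ is small,
\begin{equation}
\label{eq:pot}
\Re\big(e^{-i\alpha}\gamma'(\rho)V(\gamma(\rho))\big)\ge\eta h^{-2}/4,\quad\rho\ge\rho_0:=h\xi_0 .
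\end{equation}

2. In the variable $\xi=y/h$, for $|y|\le1$,
\[
h^2V=(4p^2-\tfrac14)\xi^{-2}+1+\cO(h),
\]
where the error is even and holomorphic. On $\cK$ we have $|j+2p|\ge j/C$ for all $j\geq1$. The Frobenius recursion then shows that
\[
h^{-\frac12-2p}\phi_\out(h\xi)\to2^{2p}\,\Gamma(1+2p)\,\xi^{1/2}I_{2p}(\xi),\quad h\to0,
\]
together with the derivative, uniformly in the parameters and locally uniformly in $\xi>0$. Here $\phi_\out$ is regarded as a function of $y$, and $I_{2p}$ is the modified Bessel function. As $\xi\to+\infty$, the logarithmic derivative of $\xi^{1/2}I_{2p}(\xi)$ tends to $1$, uniformly for bounded $p$. So we can fix $\xi_0$ large enough that, for small $h$, both \eqref{eq:pot} and the following hold:
\begin{equation}
\label{eq:bdry}
\phi_\out(\rho_0)\ne0,\qquad |h\,\phi_\out'(\rho_0)/\phi_\out(\rho_0)-1|\le\eta/2 .
\end{equation}

3. Suppose that $B_a(\omega,E)=0$. By Lemma \ref{lem:cont}, $f(\rho):=\phi_\out(\gamma(\rho))$ decays faster than any exponential, and so does $f'$. It satisfies $-(f'/\gamma')'+\gamma'Vf=0$. Multiplying by $\bar f$ and integrating gives
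\[
f'(\rho_0)\overline{f(\rho_0)}+\int_{\rho_0}^\infty\big(\gamma'^{-1}|f'|^2+\gamma'V|f|^2\big)\,d\rho=0 .
\]
By \eqref{eq:kin}, \eqref{eq:pot} and \eqref{eq:bdry}, $e^{-i\alpha}$ times the left side has positive real part. This is a contradiction.
\end{proof}

For fixed $m$ and $a<1$, case (b) holds on any compact set, with a suitable $C_0$. For $a=1$, case (a) holds on compact sets disjoint from $R_m$. This justifies the definition \eqref{eq:mult}.

\begin{lem}
\label{lem:disc}
The set $\QNM_m(a)$ is discrete, with finite multiplicities, in $\CC\setminus R_0$ if $a<1$, and in $\CC\setminus(R_0\cup R_m)$ if $a=1$.
\end{lem}

\begin{proof}
Locally $\QNM_m(a)$ is the zero set of the holomorphic function \eqref{eq:mult}. Its interior is thus open and closed in the region considered, which is connected. It is enough to find one point outside $\QNM_m(a)$.

Take $\omega\in i(0,\infty)$, so that $p>0$ and $\Re c=2p$. Since $a\omega$ is imaginary, \eqref{eq:ang} gives $\Re E\ge s^2$. The zeroth order coefficient in \eqref{eq:psi} therefore has positive real part for $z>0$. If $B_a(\omega,E)=0$, then \eqref{eq:psi} has a nonzero solution which behaves like $z^p$ at $0$ and decays rapidly at infinity. Pairing the equation with $\psi$ on $(0,\infty)$ and taking the real part shows that this is impossible.
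\end{proof}

For bounded $E$ we compare decaying solutions by means of the next lemma.

\begin{lem}
\label{lem:weyl}
For $j=1,2$, let $V_j=\cO(e^{2t})$ be continuous on $[T,\infty)$, with $|V_j|\le C_1$ on $[T,T+1]$. Suppose that $\Re(e^{-i\alpha_j}V_j)\ge1$ for some $\alpha_j\in\RR$ with $\cos\alpha_j\ge\eta>0$. Let $f_j\not\equiv0$ solve $f_j''=V_jf_j$, with Cauchy data decaying faster than any exponential. Then $f_j(T)\neq0$. If we normalize so that $f_j(T)=1$, then
\[
\|f_j\|_{H^1(T,\infty)}\le C,\qquad|f_1'(T)-f_2'(T)|\le C\|(V_1-V_2)f_2\|_{L^2(T,\infty)},
\]
where $C$ depends only on $\eta$ and $C_1$.
\end{lem}

\begin{proof}
Integration by parts gives $\int_T^\infty(|f_j'|^2+V_j|f_j|^2)\,dt=-f_j'(T)\overline{f_j(T)}$. The equation on $[T,T+1]$ gives $|f_j'(T)|\le C\|f_j\|_{H^1}$. Hence $\eta\|f_j\|_{H^1}^2\le C|f_j(T)|\,\|f_j\|_{H^1}$, which proves the first two claims. The last one follows from
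\[
f_1'(T)-f_2'(T)=-\int_T^\infty(V_1-V_2)f_1f_2\,dt .\qedhere
\]
\end{proof}

By the periodicity of $V$, the function $\phi_-(t):=\phi_+(t+2\pi i)$ is also a solution of \eqref{eq:V}. We can now state the main estimate for bounded $E$.

\begin{prop}
\label{prop:conv}
Fix $m$, and let $(\omega,E)$ range over a compact set on which $\omega\notin R_0$.

\noindent
{\rm (a)} Suppose that $2p+2im\notin(-\infty,0]$ on this set. Then there is $T$ such that $\phi_\hor(T)\ne0$ for small $\epsilon\ge0$, and
\[
F_\epsilon:=\cW(\phi_\out,\phi_\hor)/\phi_\hor(T)\quad\text{satisfies}\quad F_\epsilon=F_0+\cO(\epsilon^2).
\]
{\rm (b)} Suppose that $2p+2im\notin[0,\infty)$ on this set. Then there is $T$ such that $\phi_+(T+i\pi)\ne0$ for small $\epsilon\geq0$, and
\[
F^\pm_\epsilon:=\cW(\phi_\out,\phi_\pm)/\phi_+(T+i\pi)\quad\text{satisfies}\quad F^\pm_\epsilon=F^\pm_0+\cO(\epsilon^2).
\]
Moreover, $\phi_+$ and $\phi_-$ are linearly independent for small $\epsilon\geq0$.
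\end{prop}

\begin{proof}
(a) Since $a=1+\cO(\epsilon^2)$, for small $\epsilon$ the number $c$ stays in a compact subset of $\CC\setminus(-\infty,0]$. With $\alpha=\frac12\arg c$ we have $\cos\alpha\geq\eta>0$ and
\[
\Re(e^{-i\alpha}V)\ge\eta(\epsilon^2e^{2t}+|c|e^t)-C\ge1,\quad t\ge T,
\]
for some $T$ independent of $\epsilon$. We apply Lemma \ref{lem:weyl} with $V_1=V$ and $V_2=V|_{\epsilon=0}$. Here $V_1-V_2=\cO(\epsilon^2e^{2t})$, and $e^{2t}f_2$ is bounded in $L^2$ by \eqref{eq:asy0}. So the Cauchy data of $\phi_\hor/\phi_\hor(T)$ at $T$ differ by $\cO(\epsilon^2)$ from their values at $\epsilon=0$. The same is true of $\phi_\out$, which is holomorphic in $(p,c,\epsilon^2,\beta^2)$.

(b) We deform to the line $\Im t=\pi$. This replaces $ce^t$ by $-ce^t$ and leaves $\epsilon^2e^{2t}$ unchanged. The argument above, with $\alpha=\frac12\arg(-c)$, applies to the Cauchy data of $\phi_+/\phi_+(T+i\pi)$ at $T+i\pi$. Solving \eqref{eq:V} along vertical segments, we get the same $\cO(\epsilon^2)$ estimate for the data of $\phi_\pm/\phi_+(T+i\pi)$ at $T$.

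For $\epsilon=0$, formula \eqref{eq:asy0} shows that on the real axis
\begin{equation}
\label{eq:pm}
\phi_\pm\sim C_\pm\exp\big(\pm2i\sqrt{-c}\,e^{t/2}-t/4\big),\quad C_\pm\neq0 .
\end{equation}
Hence $\cW(\phi_+,\phi_-)\ne0$ for $\epsilon=0$. By the convergence just proved, this persists for small $\epsilon$.
\end{proof}

\section{zero-damped modes}
\label{s:zdm}

Near $R_m$ the real axis is not an admissible contour, but the lines $\Im t=\pm\pi$ are. This leads to an exact quantization condition.

\begin{lem}
\label{lem:quant}
In the setting of Proposition \ref{prop:conv}{\rm (b)}, for small $\epsilon>0$,
\[
B_a\simeq F_\epsilon^-+e^{2\pi(2\omega-am)/\epsilon}F_\epsilon^+ .
\]
For $\epsilon=0$ we have $B_1\simeq F_0^\pm$ on the set $\pm(\Re\omega-m/2)>0$.
\end{lem}

\begin{proof}
The expansion of $\phi_+$ in \eqref{eq:asy} holds on both lines $\Im t=0$ and $\Im t=2\pi$. So $\phi_-/\phi_+\to-e^{2\pi i\mu}$ as $t\to+\infty$ on the real axis. The solution $\phi_-+e^{2\pi i\mu}\phi_+$ is therefore a multiple of $\phi_\hor$. The factor is holomorphic, and it does not vanish because $\phi_+$ and $\phi_-$ are independent. Since $2\pi i\mu=2\pi(2\omega-am)/\epsilon$, Lemma \ref{lem:cont} gives the first claim.

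For $\epsilon=0$ we have $\Im c=-4(\Re\omega-m/2)$. By \eqref{eq:pm}, $\phi_\pm$ decays along the real axis when $\pm\Im c<0$. It is then a nonzero multiple of $\phi_\hor$.
\end{proof}

At the tip of $R_m$ the parameter $c$ is of size $\epsilon$, and we rescale.

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\omega=\frac12am+\frac i2\epsilon\mu$ with $|\mu|\le C$. By Proposition \ref{prop:large}(b), only finitely many eigenvalues $E_l(a\omega)$ contribute, and they are simple and holomorphic near $a\omega=m/2$. Also, only finitely many $G_l$ have zeros in $|\mu|\leq C$. No $G_l$ vanishes identically, since the two terms in \eqref{eq:G} have different zeros. By Hurwitz's theorem and Lemma \ref{lem:cont}, it suffices to prove the following for each $l$: with $E=E_l(a\omega)$, and after multiplication by a nowhere vanishing holomorphic function, $\cW(\phi_\out,\phi_\hor)$ converges uniformly to $G_l(\mu)$.

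We have $p=p_0+\cO(\epsilon)$, where $p_0=-im$, and $\beta^2=\beta_l^2+\cO(\epsilon)$, $c=2\epsilon\mu$. Let $\varsigma=\Re\beta_l\geq0$. We shall evaluate the Wronskian at
\[
t_1=\tfrac12\log(1/\epsilon).
\]

1. Consider $f''=(\beta_l^2+q)f$ on an interval $[0,\ell]$, $\ell=t_1+\cO(1)$, where $\int_0^\ell(1+\rho)|q(\rho)|\,d\rho=\cO(1)$. By Duhamel's formula and Gronwall's inequality, the map taking Cauchy data at $\rho'$ to Cauchy data at $\rho\ge\rho'$ is $\cO((1+\rho-\rho')e^{\varsigma(\rho-\rho')})$.

Take two such equations, with $\int_0^\ell|q_1-q_2|=\cO(\epsilon^{1/2})$. Take solutions whose data at $0$ are bounded and differ by $\cO(\epsilon)$. Duhamel's formula then shows that their data at $\ell$
\begin{equation}
\label{eq:gron}
\text{are }\ \cO(t_1\epsilon^{-\varsigma/2})\quad\text{and differ by}\quad\cO(\epsilon^{1/2}t_1^2\,\epsilon^{-\varsigma/2}).
\end{equation}

2. Let $V^0$ and $\phi^0$ be $V$ and $\phi_\out$ for $\epsilon=c=0$, $p=p_0$, $\beta=\beta_l$. Fix a large $T$. On $[T,t_1]$ we have $V^0=\beta_l^2+\cO(e^{-t})$ and $V-V^0=\cO(\epsilon e^t)$. The data of $\phi_\out$ and $\phi^0$ at $T$ differ by $\cO(\epsilon)$. So \eqref{eq:gron} applies to these two solutions at $t_1$.

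For $\epsilon=c=0$, equation \eqref{eq:psi} is hypergeometric. Its solutions behave like $z^{\pm p_0}$ at $0$, like $(z+p_0)^{\pm s}$ at $-p_0$, and like $z^{-1/2\pm\beta_l}$ at infinity. Thus $\phi^0$ corresponds to a multiple of
\[
\psi=z^{p_0}(z+p_0)^s\,{}_2F_1\big(\tfrac12+p_0+s+\beta_l,\ \tfrac12+p_0+s-\beta_l;\ 1+2p_0;\ -z/p_0\big).
\]
Put
\[
b_\pm=\frac{\Gamma(\pm2\beta_l)\,p_0^{\mp\beta_l}}{\Gamma(\frac12\pm\beta_l+p_0+s)\,\Gamma(\frac12\pm\beta_l+p_0-s)} .
\]
The connection formulas \cite[\S15.8]{DLMF} give, as $t\to+\infty$ and up to a nonzero constant factor,
\[
\phi^0=\begin{cases}
(b_++o(1))e^{\beta_lt},&\beta_l>0,\\
b_+e^{\beta_lt}+b_-e^{-\beta_lt}+o(1),&\beta_l\notin\RR,\\
t+\mathrm{const}+\cO(e^{-t/2}),&\beta_l=0.
\end{cases}
\]
These expansions can be differentiated. The leading coefficients do not vanish, because no Gamma function in the denominator is at a pole. Indeed, its argument is not real when $\beta_l\in\RR$, and has real part in $\frac12+\ZZ$ otherwise.

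3. Let $\tau=t+\log(2\epsilon)$, so that $t_1$ corresponds to $\tau_1=-t_1+\log2$. For $\tau\geq\tau_1$,
\[
V=V^1+\cO\big(\epsilon(1+e^{-\tau})\big),\qquad V^1:=\tfrac14e^{2\tau}+\mu e^\tau+\beta_l^2 .
\]
The decaying solution for $V^1$ is $\phi^1=e^{-\tau/2}W_{-\mu,\beta_l}(e^\tau)$, where $W_{-\mu,\beta_l}$ is the Whittaker function.

Fix $T'$ so large that Lemma \ref{lem:weyl} applies to $V$ and $V^1$ on $\tau\geq T'$, with $\alpha_j=0$. Let $\tilde\phi$ be the multiple of $\phi_\hor$ which equals $\phi^1$ at $\tau=T'$. By that lemma the factor is holomorphic in $\mu$ and nonzero, and the data of $\tilde\phi$ and $\phi^1$ at $T'$ differ by $\cO(\epsilon)$. Step 1, with $\rho=T'-\tau$, shows that \eqref{eq:gron} applies to $\tilde\phi$ and $\phi^1$ at $\tau_1$.

Put $g_\pm=\Gamma(\pm2\beta_l)/\Gamma(\frac12\pm\beta_l+\mu)$. By \cite[\S13.14]{DLMF}, as $\tau\to-\infty$,
\[
\phi^1=\begin{cases}
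(g_++o(1))e^{-\beta_l\tau},&\beta_l>0,\\
g_+e^{-\beta_l\tau}+g_-e^{\beta_l\tau}+o(1),&\beta_l\notin\RR,\\
-\tau/\Gamma(\frac12+\mu)+g_0(\mu)+\cO(e^{\tau/2}),&\beta_l=0,
\end{cases}
\]
where $g_0$ is entire. These expansions are uniform in $|\mu|\le C$ and can be differentiated.

4. By \eqref{eq:gron},
\[
\cW(\phi_\out,\tilde\phi)=\cW(\phi^0,\phi^1)|_{t=t_1}+\cO(\epsilon^{1/2}t_1^3\,\epsilon^{-\varsigma}).
\]
Inserting the expansions, we find that up to a nonzero constant factor
\[
\cW(\phi_\out,\tilde\phi)=\begin{cases}
(2\epsilon)^{-\beta_l}\big(b_+g_++o(1)\big),&\beta_l>0,\\
(2\epsilon)^{-\beta_l}b_+g_+-(2\epsilon)^{\beta_l}b_-g_-+o(1),&\beta_l\notin\RR,\\
\log(2\epsilon)/\Gamma(\frac12+\mu)+\cO(1),&\beta_l=0 .
\end{cases}
\]
The second line tends to \eqref{eq:G}. The first and third lines, divided by $(2\epsilon)^{-\beta_l}b_+\Gamma(2\beta_l)$ and $\log(2\epsilon)$ respectively, tend to $1/\Gamma(\frac12+\beta_l+\mu)$. This proves the convergence.

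For real $\beta_l$ no subsequence was needed. The last claim of the theorem follows, since $\frac12am=\frac12m+\cO(\epsilon^2)$ and $\frac12\epsilon=\kappa+\cO(\epsilon^2)$.
\end{proof}

\section{Proof of convergence}
\label{s:poc}

Theorem \ref{thm:1} will follow from Proposition \ref{prop:large} and the quantitative statement below. We write $D(\omega_0,\delta)$ for the open disc with center $\omega_0$ and radius $\delta$.

\begin{thm}
\label{thm:3}
{\rm (a)} Let $\omega_0\notin R_0\cup R_m$ have multiplicity $N\ge0$ in $\QNM_m(1)$. There is $\delta>0$ such that, for $a$ close to $1$, the disc $D(\omega_0,\delta)$ contains exactly $N$ elements of $\QNM_m(a)$, counted with multiplicity. If $N\geq1$, they satisfy
\[
|\omega-\omega_0|\le C(1-a)^{1/N}.
\]
{\rm (b)} Let $m\ne0$, and let $I\subset R_m\setminus\{m/2\}$ be a compact segment. Let $E(\sigma)$ be a simple eigenvalue of $\cA_m(\sigma)$ which is holomorphic near $I$. For all but finitely many $\omega_0\in I$ there are $\delta>0$ and a function $g$, holomorphic in $D(\omega_0,3\delta)$, with the following property. For small $\epsilon>0$, and for each $n\in\ZZ$ with $\omega_n^0:=\frac m2-\frac i2\epsilon n\in D(\omega_0,2\delta)$, the function $\omega\mapsto B_a(\omega,E(a\omega))$ has a simple zero
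\[
\omega_n=\omega_n^0+\epsilon g(\omega_n^0)+\cO(\epsilon^2).
\]
It has no other zeros in $D(\omega_0,\delta)$.
\end{thm}

\begin{proof}
(a) Near $\omega_0$, and for $a$ close to $1$, case (a) of Proposition \ref{prop:large} holds uniformly. So we can use a single $L$ in \eqref{eq:mult}, chosen so that $\cA_m(\omega_0)$ has no eigenvalue with $|E|=L$. Apply Proposition \ref{prop:conv}(a) for $\omega$ near $\omega_0$ and $|E|\le L+1$, and put
\[
d_\epsilon(\omega):=\det F_\epsilon(\omega,\mathbf A(a\omega)).
\]
Since $F_\epsilon\simeq B_a$, the zeros of $d_\epsilon$ near $\omega_0$ are the elements of $\QNM_m(a)$, with multiplicities.

We have $F_\epsilon=F_0+\cO(\epsilon^2)$ and $\mathbf A(a\omega)=\mathbf A(\omega)+\cO(\epsilon^2)$. Cauchy's formula for the functional calculus then gives
\[
d_\epsilon=d_0+\cO(\epsilon^2).
\]
By Lemma \ref{lem:disc}, $|d_0(\omega)|\ge|\omega-\omega_0|^N/C$ on a small closed disc centered at $\omega_0$. Rouch\'e's theorem shows that $d_\epsilon$ has $N$ zeros in this disc. They satisfy $|\omega-\omega_0|^N\le C\epsilon^2\le2C(1-a)$.

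(b) On $I$ we have $2p+2im<0$ and $\omega\notin R_0$. So Proposition \ref{prop:conv}(b) applies near $I$. Put
\[
f^\pm_\epsilon(\omega):=F_\epsilon^\pm(\omega,E(a\omega))=f_0^\pm(\omega)+\cO(\epsilon^2).
\]
By Lemma \ref{lem:quant}, the zeros of $f_0^\pm$ on one side of $I$ belong to $\QNM_m(1)$, which is discrete. Hence neither $f_0^+$ nor $f_0^-$ vanishes identically, and they have finitely many zeros on $I$.

Let $\omega_0\in I$ be any other point. On the closure of a small disc $D(\omega_0,3\delta)$ we can choose holomorphic branches
\[
g_\epsilon=\frac1{4\pi}\log\big(-f^-_\epsilon/f^+_\epsilon\big)=g+\cO(\epsilon^2),\qquad g:=g_\epsilon|_{\epsilon=0} .
\]
By Lemma \ref{lem:quant}, $B_a(\omega,E(a\omega))=0$ in this disc if and only if
\begin{equation}
\label{eq:BS}
\omega=\tfrac12am-\tfrac i2\epsilon n+\epsilon g_\epsilon(\omega)\quad\text{for some }n\in\ZZ .
\end{equation}
If $\omega_n^0\in D(\omega_0,2\delta)$ and $\epsilon$ is small, the right side is a contraction of the closed disc of radius $5\delta/2$. Its fixed point $\omega_n$ has the stated expansion. It is a simple zero because $1-\epsilon g_\epsilon'\ne0$. Conversely, a solution of \eqref{eq:BS} in $D(\omega_0,\delta)$ is within $\cO(\epsilon)$ of $\omega_n^0$, so it is one of these fixed points.
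\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Part (i) follows from Lemma \ref{lem:disc} and Theorem \ref{thm:3}(a), by covering a compact set with finitely many discs.

For (ii), let $I$ be any compact segment in $R_m\setminus\{m/2\}$. For large $l$, the eigenvalue of $\cA_m(\sigma)$ near $l(l+1)$ is simple and holomorphic near $I$. By Theorem \ref{thm:3}(b), all but finitely many points of $I$ are at distance $\cO(\epsilon)$ from $\QNM_m(a)$. The set of $\omega$ with $\operatorname{dist}(\omega,\QNM_m(a))\to0$ is closed, so it contains $R_m$.

For (iii), let $\omega\in\cK$, $a\ge\frac12$, and let $|m|$ be large. Then $c=2p+2iam$ is nonzero and $|\arg c|\le3\pi/4$. By \eqref{eq:El}, every eigenvalue of $\cA_m(a\omega)$ satisfies $|E|\geq m^2-C$. Proposition \ref{prop:large} now shows that $\omega\notin\QNM_m(a)$.
\end{proof}

\end{document}
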